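# An optimal-complexity multilevel Schwarz method for high-frequency Helmholtz problems in rough media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a multilevel hybrid Schwarz method solves finite-element discretisations of the 3-d Helmholtz equation in $O(N)$ operations per digit of accuracy, uniformly in the wavenumber $k$, where $N$ is the number of unknowns. The refractive index need only be bounded and measurable, and trapping is allowed. The meshwidth $h$ must make $(kh)^2C_{\rm sol}$ small, where $C_{\rm sol}$ is the norm of the solution operator; this is the condition under which linear elements are accurate. The method is a multigrid cycle of index seven in which an artificial absorption is multiplied by four at each coarsening. It has no problem-adapted basis functions and no global coarse solve.

We also prove a matching lower bound. For such media, every deterministic algorithm that computes the solution to accuracy $\tau$ needs, in the worst case, $\gtrsim (k^2C_{\rm sol}/\tau)^{d/2}$ linear measurements of the medium. In this sense the pollution effect is unavoidable. At fixed accuracy, the complexity of the 3-d problem with $C_{\rm sol}\lesssim k$ is therefore exactly of order $k^{9/2}$. In 2-d it is $k^3$, up to an arbitrarily small power of $k$.

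## 1. Introduction

### 1.1. Context and motivation

Multilevel methods solve finite-element discretisations of Laplace's equation with work proportional to the number of unknowns. It is an old question whether this is possible for the Helmholtz equation, uniformly in $k$; see [13] for why the classical methods fail. The classical multigrid and Schwarz theory for indefinite problems [3, 5] treats $k$ as fixed.

The recent $k$-explicit theory concerns two-level methods. Let $C_{\rm sol}$ be the norm of the solution operator, normalised so that $C_{\rm sol}\sim k$ for nontrapping problems. For a coarse space of degree-$p$ polynomials on a mesh of width $H$, Galkowski and Spence [16] proved $k$-independent convergence of a hybrid Schwarz method when $(kH)^pC_{\rm sol}$ is small. Galkowski, Spence, and Tournier [18] proved convergence in $O(\log k)$ iterations when $(kH)^{2p}C_{\rm sol}$ is small, and their experiments indicate that this condition is sharp. Coarse spaces with $p\sim\log k$ are analysed in [20], and problem-adapted ones in, e.g., [14, 24].

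These analyses assume that the coarse problem is solved exactly. That problem is itself a high-frequency Helmholtz problem, and both [16] and [20] explicitly leave aside how to solve it. For fixed $p$, the coarse mesh obeys the same condition as the fine mesh, so the two-level results cannot be applied recursively down to a cheap level. Sweeping methods [11] and parallel Schwarz methods with absorbing layers [32] scale well in experiments. However, we know of no proof in the literature that any method has linear complexity uniformly in $k$.

This paper gives a multilevel theory that accounts for all of the work, together with a matching lower bound. There are three conclusions.

1. In 3-d, on meshes satisfying the accuracy condition for linear elements, the Galerkin system can be solved in $O(N)$ operations per digit, including set-up. The coarsest mesh has a fixed number of points per wavelength.
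2. For bounded measurable media, no deterministic algorithm avoids the pollution effect once its set-up is counted.
3. For such media in 3-d, linear elements with the solver in Point 1 have the best possible dependence on $k$ among all deterministic algorithms.

### 1.2. Informal statement of the main results

#### 1.2.1. The Helmholtz problem

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded Lipschitz domain. Let $\mathcal V$ consist of the functions in $H^1(\Omega)$ that vanish on a possibly empty part $\Gamma_D$ of $\partial\Omega$. For $k\ge1$, let
$$a(u,v):=\int_\Omega\Big(k^{-2}(A\nabla u)\cdot\overline{\nabla v}-n\,u\overline v\Big)-{\rm i}k^{-1}\int_{\partial\Omega}\beta\,u\overline v. \tag{1.1}$$
Here $A$ is real, symmetric, bounded, and uniformly positive definite, and $\beta\geq0$ is bounded. Both are independent of $k$. The *medium* $n\in L^\infty(\Omega;\mathbb C)$ may depend on $k$, and we assume only that
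$$\|n\|_{L^\infty}\le n_{\max}\quad\text{and}\quad \operatorname{Im}n\ge0 .$$
This covers truncation by an impedance condition or by a complex absorbing potential, and also closed cavities.

Let $(\cdot,\cdot)_0$ be the $L^2(\Omega)$ inner product, and let
$$(u,v)_1:=k^{-2}(A\nabla u,\nabla v)_0+(u,v)_0 , \tag{1.2}$$
with associated norms $\|\cdot\|_0$ and $\|\cdot\|_1$. Given $f\in L^2(\Omega)$, we seek $u\in\mathcal V$ with $a(u,v)=(f,v)_0$ for all $v\in\mathcal V$. We set $C_{\rm sol}=C_{\rm sol}(n):=\sup_f\|u\|_1/\|f\|_0$, with $C_{\rm sol}=\infty$ if the problem is not well posed.

We assume that $\Omega$, $A$, and the boundary conditions give $H^2$ regularity (Assumption 4.1). This places no condition on $n$.

#### 1.2.2. The discretised problem and the preconditioner

Let $\mathcal V_h$ consist of Lagrange elements of fixed degree on a uniformly refined mesh of width $h$. Let $N:=\dim\mathcal V_h$, let $\mathsf A$ be the Galerkin matrix, and let $u_h$ be the Galerkin solution.

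Fix a coarsening factor $b$, a power of two, and a small constant $\kappa>0$. Let $\mathcal V_0\subset\dots\subset\mathcal V_J=\mathcal V_h$ be the finite-element spaces with meshwidths $h_j=b^{J-j}h$, where $J$ is the largest integer for which $kh_0\le\kappa^2$. Let $\mathsf A_j$ be the Galerkin matrix in $\mathcal V_j$ of
$$a(u,v)-{\rm i}\epsilon_j(u,v)_0,\qquad\text{where }\epsilon_j:=(kh_j/\kappa)^2. \tag{1.3}$$
Let $\mathsf R_j^T$ be the matrix of the inclusion $\mathcal V_{j-1}\subset\mathcal V_j$.

On level $j$, cover the degrees of freedom by index sets whose basis functions are supported in subdomains of diameter $\lesssim h_j$. Suppose that each element lies in at most $\Lambda$ subdomains. Let
$$\mathsf G_j:=\Lambda^{-1}\sum_\ell \mathsf R_{j,\ell}^T\,\mathsf D_{j,\ell}^{-1}\,\mathsf R_{j,\ell}, \tag{1.4}$$
where $\mathsf R_{j,\ell}$ restricts to the $\ell$th index set and $\mathsf D_{j,\ell}$ is the corresponding Galerkin matrix of (1.2). Index sets with one member give damped Jacobi.

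We define approximate inverses $\mathsf B_j$ of $\mathsf A_j$ recursively. For $j\ge1$, the vector $\mathsf B_j\mathbf r$ is obtained from $\mathbf x=0$ by performing the following two steps $\gamma$ times:
$$\begin{aligned}&\text{once:}&&\mathbf x\leftarrow\mathbf x+\mathsf R_j^T\mathsf B_{j-1}\mathsf R_j(\mathbf r-\mathsf A_j\mathbf x),\\ &\text{then $\nu$ times:}&&\mathbf x\leftarrow\mathbf x+\mathsf G_j(\mathbf r-\mathsf A_j\mathbf x).\end{aligned} \tag{1.5}$$
The vector $\mathsf B_0\mathbf r$ is obtained from $\mathbf x=0$ by $\nu_0$ steps of $\mathbf x\leftarrow\mathbf x+\omega\mathsf G_0(\mathbf r-\mathsf A_0\mathbf x)$, where $\omega\in\mathbb C$. The only matrices that are ever inverted have bounded size.

#### 1.2.3. Informal statement of the main result

**Theorem 1.1.** *Let $d=3$, $b=2$, and $\gamma=7$. There exist $\kappa,\nu,\nu_0,\omega,c$, and $C$, independent of $k$, $h$, and $n$, such that the following holds. If*
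$$(kh)^2\max\{1,C_{\rm sol}\}\le c, \tag{1.6}$$
*then $\mathsf A$ is invertible, and the iteration $\mathbf u^{m+1}=\mathbf u^m+\mathsf B_J(\mathbf f-\mathsf A\mathbf u^m)$ with $\mathbf u^0=0$ satisfies*
$$\|u_h-u^m\|_1\le C\,2^{-m}\big(\|f\|_0+\|u_h\|_0\big). \tag{1.7}$$
*The set-up, the storage, and each iteration cost at most $CN$.*

The precise statement is Theorem 6.1. We make the following remarks.

(i) The system being solved has no artificial absorption. The preconditioner does not use the value of $C_{\rm sol}$, and $C_{\rm sol}$ need not be polynomially bounded in $k$.

(ii) Condition (1.6) is the standard accuracy condition for linear elements [23, 31, 17]. For nontrapping problems it says that $k^3h^2$ is small. It is implied by the mesh condition of [16] for $p\le2$, and is the mesh condition of [18] for $p=1$. Those papers impose their conditions on the coarse mesh, whereas (1.6) involves only the finest one.

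(iii) In 2-d, given $\delta>0$, the same result holds for suitable $b$ and $\gamma$, with cost $C_\delta N(kh)^{-\delta}$ per iteration.

(iv) The theorem has the following limitations.

- For smooth media and higher degrees, accurate meshes can be much coarser than (1.6). We claim nothing on such meshes.
- Perfectly matched layers are not covered, because the proof uses $\operatorname{Im}a(v,v)\le0$.
- The result concerns total work and not parallel time, since the coarsest level is visited $7^J$ times.
- We do not compute admissible values of $\kappa$ and $\nu$, and we report no experiments.

#### 1.2.4. The main result is optimal

Under (1.6), a nontrapping problem has $N\gtrsim k^{3d/2}$ unknowns, although a wave of frequency $k$ has only about $k^d$ degrees of freedom. This is the pollution effect. One might suspect that Theorem 1.1 holds only because $N$ is wastefully large. For bounded measurable media, this is not so.

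Let $\Omega=(0,1)^d$, $A=I$, $\beta=1$, and $\Gamma_D=\emptyset$. Fix a sufficiently large constant $C_*$. Consider the media and data with
$$\tfrac12\le n\le\tfrac32,\qquad C_{\rm sol}(n)\le C_*k,\qquad \|f\|_0\le (C_*k)^{-1}, \tag{1.8}$$
so that $\|u\|_1\le1$.

An *algorithm* learns about $n$ and $f$ by evaluating linear functionals, such as cell averages or entries of a Galerkin matrix. It may choose these adaptively. Its *cost* is the number of such evaluations plus the number of arithmetic operations. Let $\operatorname{comp}(k,\tau)$ be the least worst-case cost of a deterministic algorithm that computes $u$ with $L^2$ error at most $\tau$ whenever (1.8) holds.

**Theorem 1.2.** *For $k$ sufficiently large and $\tau$ sufficiently small,*
$$\begin{aligned}c\,k^{9/2}\tau^{-3/2}&\le\operatorname{comp}(k,\tau)\le C\,k^{9/2}\tau^{-3/2}\log(1/\tau)&&\text{if }d=3,\\ c\,k^{3}\tau^{-1}&\le\operatorname{comp}(k,\tau)\le C_\delta\,k^{3}\tau^{-1}(k/\tau)^\delta&&\text{if }d=2,\text{ for every }\delta>0.\end{aligned}$$
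*The upper bounds are attained by linear elements and the cycle (1.5). The lower bounds hold even if arithmetic is free.*

The precise statement is Corollary 6.2, which shows that the dependence on $C_{\rm sol}$ is also sharp. We make the following remarks.

(i) Babuška and Sauter [2] proved that pollution is unavoidable for a class of discretisations with fixed stencils. For sufficiently regular media it is avoided by the $hp$-FEM [27, 15]. Multiscale methods (see, e.g., [28, 24]) need far fewer basis functions than linear elements, and apply to rough media. Theorem 1.2 shows that, in the worst case, computing such a basis requires $\gtrsim k^{3d/2}$ measurements of the medium.

(ii) The mechanism is as follows. An oscillation in $n$ with order-one amplitude and length scale $H\ll k^{-1}$ acts like a *one-signed* change in $n$ of size $(kH)^2$, whatever the signs of its individual bumps. It therefore changes the solution by about $k(kH)^2$. The signs can be chosen to hide the oscillation from any $cH^{-d}$ linear measurements.

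Such effective potentials are known in the spectral theory of oscillatory potentials [10]. The use of two indistinguishable inputs is the standard adversary argument of information-based complexity [30].

(iii) The lower bound concerns deterministic algorithms and media with no control on their derivatives. It says nothing about randomised algorithms, or about spreading a set-up cost over many right-hand sides.

### 1.3. Discussion about the absorption and the cycle index

Absorption is a familiar preconditioning device [12]. In the scaling of (1.1), absorption $\epsilon\lesssim k^{-1}$ gives a good preconditioner for nontrapping problems [19]. However, the standard multigrid methods analysed in [7] need $\epsilon\sim1$. The cycle (1.5) passes between these two values gradually.

Level-dependent absorption was proposed by Cools, Reps, and Vanroose [8]. Compensating for a weak coarse correction by visiting the coarse level several times is the idea behind algebraic multilevel iterations [1]. What is new here is the scaling (1.3) together with a proof that it gives optimal complexity. The argument has three parts.

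- On functions of frequency about $k$, discretisation on level $j$ perturbs the operator by about $(kh_j)^2$. Absorption $\epsilon_j$ bounds the solution operator by $1/\epsilon_j$. The product of these quantities is $\kappa^2$, so each level resolves its own absorbing problem.
- Suppose the problem with absorption $4\epsilon$ is solved with relative error $\theta$, and is used to precondition the problem with absorption $\epsilon$. Then each step multiplies the error by at most $(3/5+\theta^2)^{1/2}$.
- For $\theta=1/4$, seven steps give a factor less than $0.237<1/4$, so the recursion closes. Since $7<2^3$, the work decreases geometrically from level to level.

The technical difficulty is that a coarse correction can turn a small rough error into a large smooth one. We therefore track the two kinds of error separately. The estimates for the rough part are the classical smoothing and approximation properties [22].

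**Outline of the paper.** §2 lists the abstract assumptions, and §3 proves the abstract convergence theorem. §4 verifies the assumptions for Helmholtz problems. §5 proves the lower bound. §6 gives the rigorous versions of Theorems 1.1 and 1.2. Appendix A relates the operators of §2 to the matrices in (1.5).

## 2. Statement of the abstract assumptions

### 2.1. The space $\mathcal V$ and the sesquilinear form $a(\cdot,\cdot)$

Let $\mathcal V\subset L^2(\Omega)$ be a Hilbert space with inner product $(\cdot,\cdot)_1$, and suppose that $\|v\|_0\le\|v\|_1$.

**Assumption 2.1 (Dissipative lower-order terms).** The form satisfies $a(u,v)=(u,v)_1+\ell(u,v)$, where, for all $u,v\in\mathcal V$,
$$|\ell(u,v)|\le C_1\big(\|u\|_0\|u\|_1\big)^{1/2}\big(\|v\|_0\|v\|_1\big)^{1/2}\quad\text{and}\quad\operatorname{Im}a(v,v)\le0. \tag{2.1}$$

Let $\zeta:=1+C_1^2/2$ and $a^+(u,v):=a(u,v)+\zeta(u,v)_0$. By Young's inequality,
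$$\operatorname{Re}a^+(v,v)\ge\tfrac12\|v\|_1^2. \tag{2.2}$$
Define $T,T^*:L^2(\Omega)\to\mathcal V$ by $a^+(Tg,v)=(g,v)_0$ and $a^+(v,T^*g)=(v,g)_0$ for all $v\in\mathcal V$.

### 2.2. The spaces $\mathcal V_j$

Let $b\ge2$, and let $\mathcal V_0\subset\dots\subset\mathcal V_J$ be finite-dimensional subspaces of $\mathcal V$. Let $\eta_j=b^{-j}\eta_0$. In the application, $\eta_j=kh_j$.

**Assumption 2.2 (Approximation of the coercive problem).** For all $j$ and all $g\in L^2(\Omega)$,
$$\min_{v\in\mathcal V_j}\|Tg-v\|_1+\min_{v\in\mathcal V_j}\|T^*g-v\|_1\le C_2\eta_j\|g\|_0 .$$

This assumption does not involve the Helmholtz solution operator.

Let $\Pi_j$ be the $L^2$-orthogonal projection onto $\mathcal V_j$. Define $P_j,D_j:\mathcal V_j\to\mathcal V_j$ by
$$(P_ju,v)_0=a(u,v),\qquad (D_ju,v)_0=(u,v)_1\qquad\text{for all }u,v\in\mathcal V_j.$$
Then $T_j:=(P_j+\zeta)^{-1}\Pi_j$ is the Galerkin approximation of $T$. By (2.2), $\|T_jg\|_1\le2\|g\|_0$.

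### 2.3. The one-level operators $G_j$

**Assumption 2.3.** The operator $G_j:\mathcal V_j\to\mathcal V_j$ is self-adjoint and positive definite with respect to $(\cdot,\cdot)_0$. The norm $\|v\|_{G_j}:=(G_j^{-1}v,v)_0^{1/2}$ satisfies
$$\|v\|_1\le\|v\|_{G_j}\quad\text{and}\quad C_3^{-1}\|v\|_0\le\eta_j\|v\|_{G_j}\le C_3\|v\|_0\qquad\text{for all }v\in\mathcal V_j. \tag{2.3}$$

### 2.4. The multilevel operators $B_j$

Given $\kappa\in(0,1)$, we require that
$$\kappa^2/b\le\eta_0\le\kappa^2. \tag{2.4}$$
Let
$$\epsilon_j:=(\eta_j/\kappa)^2,\qquad\lambda_j:=\kappa/\eta_j,\qquad z_j:=\zeta+{\rm i}\epsilon_j,\qquad L_j:=P_j-{\rm i}\epsilon_j.$$
By (2.1), $L_j$ is invertible. We repeatedly use the relations
$$\eta_j^{1/2}\le\kappa,\qquad\lambda_j\eta_j=\kappa,\qquad\eta_j^2/\epsilon_j=\kappa^2,\qquad\eta_j/\epsilon_j=\kappa\lambda_j\ge1. \tag{2.5}$$

Let $S_j:=I-G_jL_j$. Define $B_j$ through its error operator $E_j=I-B_jL_j$, where
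$$E_0:=(I-\omega G_0L_0)^{\nu_0},\qquad E_j:=F_j^{\,\gamma},\qquad F_j:=S_j^\nu\big(I-B_{j-1}\Pi_{j-1}L_j\big)\quad(j\geq1). \tag{2.6}$$

## 3. The main abstract result and its proof

### 3.1. Statement of the main abstract result

Let
$$\theta:=\frac1{2b},\qquad q:=\Big(\frac{b^2-1}{b^2+1}+\theta^2\Big)^{1/2}.$$
Then $3/5<q^2\le1-b^{-2}$. We require the cycle index $\gamma$ to satisfy
$$q^\gamma<\theta. \tag{3.1}$$
If $b=2$, then $q^2=53/80$ and $q^{14}<0.057<1/16$, so $\gamma=7$ is admissible. For every $b\geq2$, the choice $\gamma=\lceil2b^2\log(2b)\rceil$ is admissible.

On $\mathcal V_J$ we use the norm
$$\|v\|_*:=\inf\big\{\|g\|_0+\lambda_J\|w\|_1\ :\ v=T_Jg+w,\ g\in L^2(\Omega),\ w\in\mathcal V_J\big\}.$$
It satisfies
$$\tfrac12\|v\|_1\le\|v\|_*\le\lambda_J\|v\|_1. \tag{3.2}$$

**Theorem 3.1 (Bound on $I-B_JP_J$).** *Let $b\ge2$, let $\gamma$ satisfy (3.1), and let $C_1,C_2,C_3>0$. There exist $\kappa,\nu,\nu_0,\omega,c$, and $C$, depending only on these five quantities, such that the following is true.*

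*Suppose that Assumptions 2.1–2.3 and (2.4) hold, and that $\rho\,\eta_J^2\le c$ for some $\rho\ge\max\{1,C_{\rm sol}\}$. Then $P_J$ is invertible and*
$$\|(I-B_JP_J)v\|_*\le\tfrac12\|v\|_*\qquad\text{for all }v\in\mathcal V_J. \tag{3.3}$$
*Given $f\in L^2(\Omega)$, let $u$ be the exact solution and $u_J:=P_J^{-1}\Pi_Jf$. Let $u^0=0$ and $u^{m+1}=u^m+B_J(\Pi_Jf-P_Ju^m)$. Then*
$$\|u_J-u^m\|_1\le C2^{-m}\big(\|f\|_0+\|u_J\|_0\big) \tag{3.4}$$
*and*
$$\|u-u_J\|_0\le C\rho\,\eta_J^2\big(\|f\|_0+\|u\|_0\big). \tag{3.5}$$

The bound (3.5) is a known type of estimate (cf. [31, 17]), included because we need it in §6.

For an arbitrary right-hand side and initial guess, (3.2) and (3.3) show that $m$ iterations multiply the error in $\|\cdot\|_1$ by at most $2^{1-m}\lambda_J$. By its minimisation property, left-preconditioned GMRES in the inner product $(\cdot,\cdot)_1$ satisfies the same bound for its relative residual.

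### 3.2. Proof of Theorem 3.1

In this subsection, $C$ depends only on $b,C_1,C_2$, and $C_3$. In particular, it is independent of $j$, $\kappa$, and $\nu$.

For $j\ge1$, define $Q_j:\mathcal V_j\to\mathcal V_{j-1}$ by $a^+(w-Q_jw,v)=0$ for all $v\in\mathcal V_{j-1}$.

**Lemma 3.2 (The coercive problem).** *For $g\in L^2(\Omega)$,*
$$\|(T-T_j)g\|_0+\eta_j\|(T-T_j)g\|_1\le C\eta_j^2\|g\|_0. \tag{3.6}$$
*For $j\ge1$, the same bound holds for $T_j-T_{j-1}$, and, for $w\in\mathcal V_j$,*
$$\|w-Q_jw\|_0\le C\eta_j\|w\|_1,\qquad\|Q_jw\|_1\le(1+C\kappa)\|w\|_1. \tag{3.7}$$

*Proof.* Céa's lemma gives $\|(T-T_j)g\|_1\le C\eta_j\|g\|_0$ and $\|w-Q_jw\|_1\le C\|w\|_1$.

Suppose that $a^+(e,v)=0$ for all $v\in\mathcal V_i$. Then $\|e\|_0^2=a^+(e,T^*e-v)$ for all such $v$, and so $\|e\|_0\le C\eta_i\|e\|_1$ by Assumption 2.2. Since $\eta_{j-1}=b\eta_j$, this proves everything except the second bound in (3.7).

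The form $a^+-(\cdot,\cdot)_1$ satisfies the first bound in (2.1) with a larger constant. Since $a^+(w-Q_jw,Q_jw)=0$,
$$\|Q_jw\|_1^2\le|(w,Q_jw)_1|+|(w-Q_jw,Q_jw)_1|\le\big(1+C\eta_j^{1/2}\big)\|w\|_1\|Q_jw\|_1 .$$
The result follows from (2.5). ∎

**Lemma 3.3 (Changing the absorption).** *The operator $I-z_jT_j$ is invertible on $L^2(\Omega)$, with*
$$\|(I-z_jT_j)^{-1}\|_{L^2\to L^2}\le C/\epsilon_j\quad\text{and}\quad T_j(I-z_jT_j)^{-1}=L_j^{-1}\Pi_j. \tag{3.8}$$
*For $j\ge1$, let $Z_j:=(I-z_{j-1}T_{j-1})^{-1}(I-z_jT_{j-1})$. Then, for all $g\in L^2(\Omega)$,*
$$\|Z_jg\|_0\le\|g\|_0\quad\text{and}\quad\|g-Z_jg\|_0+\theta\|Z_jg\|_0\le q\|g\|_0. \tag{3.9}$$

*Proof.* Let $M_j:=-{\rm i}\epsilon_jL_j^{-1}\Pi_j$. If $y=L_j^{-1}\Pi_jg$, then $(g,y)_0=a(y,y)-{\rm i}\epsilon_j\|y\|_0^2$. Hence $\operatorname{Im}(y,g)_0\ge\epsilon_j\|y\|_0^2$, that is,
$$\|M_jg\|_0^2\le\operatorname{Re}(M_jg,g)_0. \tag{3.10}$$
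In particular, $\|L_j^{-1}\Pi_j\|_{L^2\to L^2}\le1/\epsilon_j$. Since $L_j=(P_j+\zeta)-z_j$, the resolvent identity gives $(I-z_jT_j)^{-1}=I+z_jL_j^{-1}\Pi_j$, and both parts of (3.8) follow.

Let $r:=\epsilon_j/\epsilon_{j-1}=b^{-2}$. By (3.8),
$$Z_j=I+(z_{j-1}-z_j)L_{j-1}^{-1}\Pi_{j-1}=I-(1-r)M_{j-1}.$$
Expanding the square and using (3.10), we obtain
$$\|Z_jg\|_0^2\le\|g\|_0^2-(1-r^2)\|M_{j-1}g\|_0^2=\|g\|_0^2-\frac{1+r}{1-r}\|g-Z_jg\|_0^2.$$
This gives the first bound in (3.9). The second follows by the Cauchy–Schwarz inequality, because $q^2=\frac{1-r}{1+r}+\theta^2$. ∎

**Lemma 3.4 (The exact coarse correction).** *Let $j\ge1$ and $v=T_jg+w$, where $g\in L^2(\Omega)$ and $w\in\mathcal V_j$. Then $y:=L_{j-1}^{-1}\Pi_{j-1}L_jv$ can be written as $y=T_{j-1}\widetilde g+Q_jw$, where*
$$\|\widetilde g-Z_jg\|_0\le C\kappa\big(\|g\|_0+\lambda_j\|w\|_1\big).$$

*Proof.* For all $\varphi\in\mathcal V_{j-1}$,
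$$a^+(y,\varphi)-z_{j-1}(y,\varphi)_0=a^+(v,\varphi)-z_j(v,\varphi)_0=(g-z_jv,\varphi)_0+a^+(Q_jw,\varphi).$$
Thus $y=T_{j-1}\widetilde g+Q_jw$ with $\widetilde g:=g+z_{j-1}y-z_jv$. Substituting the expressions for $y$ and $v$ into this definition gives
$$(I-z_{j-1}T_{j-1})\widetilde g=(I-z_jT_{j-1})g+s,$$
where
$$s:=-z_j(T_j-T_{j-1})g+{\rm i}(\epsilon_{j-1}-\epsilon_j)Q_jw-z_j(w-Q_jw).$$
By Lemma 3.2, $\|s\|_0\le C\eta_j^2\|g\|_0+C(\epsilon_j+\eta_j)\|w\|_1$. By (3.8), $\|\widetilde g-Z_jg\|_0\le C\|s\|_0/\epsilon_j$. The result follows from (2.5). ∎

**Lemma 3.5 (The one-level steps).** *Let $j\ge1$ and $\nu\kappa\le1$. For all $w\in\mathcal V_j$ and $g\in L^2(\Omega)$,*
$$\|S_j^\nu w\|_1\le(1+C\nu\kappa)\|w\|_1, \tag{3.11}$$
$$\|S_j^\nu(w-Q_jw)\|_1\le C(\nu^{-1/2}+\nu\kappa)\|w\|_1, \tag{3.12}$$
$$\lambda_j\|(S_j^\nu-I)T_jg\|_1\le C\nu\kappa\|g\|_0. \tag{3.13}$$

*Proof.* Let $\widehat S:=I-G_jD_j$. The operator $G_jD_j$ is self-adjoint in the inner products of both $\|\cdot\|_1$ and $\|\cdot\|_{G_j}$. By (2.3), its spectrum lies in $(0,1]$. Therefore $\|\widehat Sv\|_1\le\|v\|_1$, and
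$$\|\widehat S^\nu v\|_1^2\le\max_{0\le t\le1}t(1-t)^{2\nu}\,\|v\|_{G_j}^2\le C\nu^{-1}\eta_j^{-2}\|v\|_0^2. \tag{3.14}$$

Next let $x:=(\widehat S-S_j)v=G_j(L_j-D_j)v$. By (2.1) and (2.3),
$$\|x\|_{G_j}^2=\ell(v,x)-{\rm i}\epsilon_j(v,x)_0\le C\|v\|_1\big(\|x\|_0\|x\|_1\big)^{1/2}\le C\eta_j^{1/2}\|v\|_1\|x\|_{G_j}.$$
Hence $\|S_j-\widehat S\|\le C\kappa$ in the operator norm induced by $\|\cdot\|_1$. It follows that
$$\|S_j^\nu-\widehat S^\nu\|\le(1+C\kappa)^\nu-1\le C\nu\kappa.$$
This proves (3.11). Combined with (3.14) and (3.7), it also proves (3.12).

Finally, $S_j^\nu-I=-\sum_{i<\nu}S_j^iG_jL_j$ and $L_jT_jg=\Pi_j(g-z_jT_jg)$. By (2.3), $\|G_jv\|_1\le(G_jv,v)_0^{1/2}\le C\eta_j\|v\|_0$. Since $\lambda_j\eta_j=\kappa$, (3.13) follows. ∎

We think of $T_jg$ as the smooth part of an error and $w$ as its rough part. The next definition records how an operator mixes the two.

**Definition 3.6.** Let $\mathsf m$ be a $2\times2$ matrix with non-negative entries. A linear map $E:\mathcal V_j\to\mathcal V_j$ is *dominated by* $\mathsf m$ if, for all $g\in L^2(\Omega)$ and $w\in\mathcal V_j$, there exist $g'\in L^2(\Omega)$ and $w'\in\mathcal V_j$ with
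$$E(T_jg+w)=T_jg'+w'\quad\text{and}\quad\begin{pmatrix}\|g'\|_0\\ \lambda_j\|w'\|_1\end{pmatrix}\le\mathsf m\begin{pmatrix}\|g\|_0\\ \lambda_j\|w\|_1\end{pmatrix}.$$
Inequalities between vectors or matrices are understood entrywise.

If $E$ is dominated by $\mathsf m$, then $E^\gamma$ is dominated by $\mathsf m^\gamma$. For $0<\alpha\le1$, let
$$\mathsf e_\alpha:=\begin{pmatrix}\theta&\alpha\\ \alpha&\alpha\end{pmatrix}.$$

**Lemma 3.7 (One pass through the cycle).** *Let $j\ge1$ and $\nu\kappa\le1$. If $E_{j-1}$ is dominated by $\mathsf e_\alpha$, then $F_j$ is dominated by*
$$\begin{pmatrix}q&\alpha\\ b\alpha&\alpha\end{pmatrix}+C\big(\nu^{-1/2}+\nu\kappa\big)\begin{pmatrix}1&1\\1&1\end{pmatrix}. \tag{3.15}$$

*Proof.* Let $v=T_jg+w$, and write $X:=\|g\|_0$ and $Y:=\lambda_j\|w\|_1$. Let $y=T_{j-1}\widetilde g+Q_jw$ be as in Lemma 3.4. By that lemma and (3.7),
$$\|\widetilde g\|_0\le\|Z_jg\|_0+C\kappa(X+Y),\qquad\lambda_{j-1}\|Q_jw\|_1\le b^{-1}(1+C\kappa)Y.$$
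We apply the hypothesis to $y$, using $\lambda_j=b\lambda_{j-1}$ and $\|Z_jg\|_0\le X$. This gives $E_{j-1}y=T_{j-1}g''+w''$, where
$$\begin{aligned}\|g''\|_0&\le\theta\|Z_jg\|_0+\alpha Y+C\kappa(X+Y),\\ \lambda_j\|w''\|_1&\le b\alpha X+\alpha Y+C\kappa(X+Y).\end{aligned} \tag{3.16}$$

Since $B_{j-1}\Pi_{j-1}L_jv=y-E_{j-1}y$, the error after the coarse correction is
$$v-y+E_{j-1}y=T_jg'+\widehat w+(w-Q_jw),$$
where
$$g':=g-\widetilde g+g'',\qquad\widehat w:=(T_j-T_{j-1})(\widetilde g-g'')+w''.$$
By Lemma 3.4, (3.16), and (3.9),
$$\|g'\|_0\le\|g-Z_jg\|_0+\theta\|Z_jg\|_0+\alpha Y+C\kappa(X+Y)\le qX+\alpha Y+C\kappa(X+Y).$$
By Lemma 3.2, (2.5), and (3.16),
$$\lambda_j\|\widehat w\|_1\le b\alpha X+\alpha Y+C\kappa(X+Y).$$

Applying $S_j^\nu$, we find that $F_jv=T_jg'+w'$, where
$$w':=(S_j^\nu-I)T_jg'+S_j^\nu\widehat w+S_j^\nu(w-Q_jw).$$
We bound these three terms by (3.13), (3.11), and (3.12), respectively, and obtain
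$$\lambda_j\|w'\|_1\le b\alpha X+\alpha Y+C(\nu^{-1/2}+\nu\kappa)(X+Y).\qquad∎$$

**Lemma 3.8 (The coarsest level).** *Given $\alpha$ and $\kappa$, there exist $\omega$ and $\nu_0$, depending only on $\alpha,\kappa,b,C_1$, and $C_3$, such that $E_0$ is dominated by $\mathsf e_\alpha$.*

*Proof.* Let $\epsilon_*:=\kappa^2/b^2$, so that $\epsilon_*\le\epsilon_0$ by (2.4). By (2.1) and (2.2),
$$\operatorname{Re}\big[(\epsilon_*+{\rm i}\zeta)(L_0v,v)_0\big]\ge\epsilon_*\big(\tfrac12\|v\|_1^2-\zeta\|v\|_0^2\big)+\zeta\epsilon_0\|v\|_0^2\ge\tfrac12\epsilon_*\|v\|_1^2.$$
By (2.3) and (2.4),
$$\|v\|_1\le\|v\|_{G_0}\le C_3b\kappa^{-2}\|v\|_1.$$
Continuity of $a(\cdot,\cdot)$ then gives $\|G_0L_0v\|_{G_0}\le C\|v\|_{G_0}$. With $\omega=t(\epsilon_*+{\rm i}\zeta)$ and $t>0$, it follows that
$$\|(I-\omega G_0L_0)v\|_{G_0}^2\le\big(1-t\,\epsilon_*\kappa^4(C_3b)^{-2}+Ct^2\big)\|v\|_{G_0}^2.$$
Fix $t$ so that the factor on the right is less than one. Then take $\nu_0$ so large that $\|E_0v\|_1\le\alpha\kappa(2b)^{-1}\|v\|_1$ for all $v$. Since $\lambda_0\le b/\kappa$,
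$$\lambda_0\|E_0(T_0g+w)\|_1\le\alpha\|g\|_0+\alpha\lambda_0\|w\|_1 .$$
This is the required bound, with $g'=0$. ∎

**Proposition 3.9 (The absorbing problems).** *There exist $\alpha\le1/8$ and $\kappa,\nu,\omega,\nu_0$, depending only on $b,\gamma,C_1,C_2$, and $C_3$, such that $E_j$ is dominated by $\mathsf e_\alpha$ for every $j$.*

No condition on $C_{\rm sol}$ is needed here.

*Proof.* Let
$$\mathsf m_\alpha:=\begin{pmatrix}q&\alpha\\ b\alpha&\alpha\end{pmatrix}+\alpha^2\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
Condition (3.1) forces $\gamma\ge2$. Hence, as $\alpha\to0$,
$$\mathsf m_\alpha^\gamma=\begin{pmatrix}q^\gamma&q^{\gamma-1}\alpha\\ bq^{\gamma-1}\alpha&0\end{pmatrix}+O(\alpha^2).$$
By (3.1), $q^\gamma<\theta$ and $bq^{\gamma-1}<1/(2q)<1$. We can therefore fix $\alpha\le1/8$ such that $\mathsf m_\alpha^\gamma\le\mathsf e_\alpha$.

Next choose $\nu$ large, and then $\kappa$ small, so that $\nu\kappa\le1$ and the matrix (3.15) is at most $\mathsf m_\alpha$. Finally, choose $\omega$ and $\nu_0$ by Lemma 3.8.

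The claim now holds for $j=0$. If it holds for $j-1$, then $F_j$ is dominated by $\mathsf m_\alpha$, by Lemma 3.7. Hence $E_j=F_j^\gamma$ is dominated by $\mathsf e_\alpha$. ∎

*Proof of Theorem 3.1.* Fix the parameters as in Proposition 3.9. The column sums of $\mathsf e_\alpha$ are at most $3/8$, so $\|E_Jv\|_*\le\frac38\|v\|_*$.

Let $\mathcal S:f\mapsto u$ be the Helmholtz solution operator. Since $u=T(f+\zeta u)$, we have $(I-\zeta T)^{-1}=I+\zeta\mathcal S$ on $L^2(\Omega)$. This operator has norm at most $C\rho$. For $z\in\{\zeta,z_J\}$, (3.6) gives $\|zT_J-\zeta T\|_{L^2\to L^2}\le C\epsilon_J$. Also $\rho\epsilon_J\le c/\kappa^2$. For $c$ sufficiently small, a Neumann series therefore gives
$$\|(I-zT_J)^{-1}\|_{L^2\to L^2}\le C\rho\qquad\text{for }z\in\{\zeta,z_J\}. \tag{3.17}$$
If $P_Jv=0$, then $v=\zeta T_Jv$, and so $v=0$. Thus $P_J$ is invertible.

Since $P_J=L_J+{\rm i}\epsilon_J$,
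$$I-B_JP_J=E_J+(I-E_J)M_J.$$
By (3.8), $M_Jv=-{\rm i}\epsilon_JT_J(I-z_JT_J)^{-1}v$. Hence, by (3.17) and (3.2),
$$\|M_Jv\|_*\le C\rho\epsilon_J\|v\|_0\le Cc\kappa^{-2}\|v\|_* .$$
Reducing $c$ if necessary, we obtain (3.3).

Since $u_J=T_J(f+\zeta u_J)$, we have $\|u_J\|_*\le\|f\|_0+\zeta\|u_J\|_0$. Together with (3.2) and (3.3), this gives (3.4). Finally,
$$(I-\zeta T_J)(u-u_J)=(T-T_J)(f+\zeta u),$$
and (3.5) follows from (3.17) and (3.6). ∎

## 4. Assumptions 2.1–2.3 are valid for Helmholtz problems with piecewise-polynomial spaces

We return to the setting of §1.2.1.

### 4.1. Definition of the finite-element spaces

Fix a conforming macro-mesh of $\Omega$ that resolves $\Gamma_D$. Its elements are images of a reference simplex under $C^2$ diffeomorphisms that are compatible on common faces. Refining the reference simplex uniformly $i$ times (in 3-d, as in [4]) gives nested shape-regular meshes. Their elements have diameters comparable to $h:=2^{-i}$. Let $\mathcal V_h\subset\mathcal V$ be the space of mapped Lagrange elements of a fixed degree $p\ge1$.

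**Assumption 4.1 ($H^2$ regularity).** There exists $C_{\rm reg}>0$ with the following property. Suppose that $k\ge1$, $g\in L^2(\Omega)$, $w\in\mathcal V$, and
$$k^{-2}(A\nabla w,\nabla v)_0-{\rm i}k^{-1}\int_{\partial\Omega}\beta w\overline v=(g,v)_0\qquad\text{for all }v\in\mathcal V.$$
Then $k^{-2}\|w\|_{H^2(K)}\le C_{\rm reg}(\|g\|_0+\|w\|_1)$ on every macro-element $K$.

**Remark 4.2 (Examples satisfying Assumption 4.1).** The assumption holds in each of the following cases.

(i) $\partial\Omega$ is $C^{1,1}$, $A$ and $\beta$ are Lipschitz, and $\Gamma_D$ is a union of components of $\partial\Omega$. This case allows impenetrable obstacles. It follows from [25, Theorem 4.18], since the conormal derivative ${\rm i}k\beta w$ has $H^{1/2}$ norm at most $Ck^2\|w\|_1$.

(ii) $\Omega$ is a convex polygon or polyhedron, $A=I$, and the boundary condition is purely Dirichlet or purely Neumann [21, §3.2.1].

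(iii) $\Omega=(0,1)^d$, $A=I$, $\beta=1$, and $\Gamma_D=\emptyset$. To see this, let $\chi(x):=\sum_i(x_i-\frac12)^2$. Its outward normal derivative equals one on every face. Thus $e^{-{\rm i}k\chi}w$ satisfies a homogeneous Neumann condition. Its Laplacian has $L^2$ norm at most $Ck^2(\|g\|_0+\|w\|_1)$, so (ii) applies. For impedance conditions on other convex domains, see [6].

### 4.2. Satisfying Assumptions 2.1–2.3

Let $\mathcal V_{j,\ell}$ be the span of the basis functions in the $\ell$th index set in (1.4). For $r\in\mathcal V_j$, let $G_jr:=\Lambda^{-1}\sum_\ell x_\ell$, where $x_\ell\in\mathcal V_{j,\ell}$ satisfies $(x_\ell,\varphi)_1=(r,\varphi)_0$ for all $\varphi\in\mathcal V_{j,\ell}$.

**Lemma 4.3.** *Suppose that Assumption 4.1 holds and that $\eta_j:=kh_j\le1$ for all $j$. Then Assumptions 2.1–2.3 hold. The constants are independent of $k$ and of the meshwidths, and depend on $n$ only through $n_{\max}$.*

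*Proof.* Assumption 2.1 follows from the signs of $\operatorname{Im}n$ and $\beta$, together with the multiplicative trace inequality $k^{-1}\|v\|_{L^2(\partial\Omega)}^2\le C\|v\|_0\|v\|_1$ [21, Theorem 1.5.1.10].

The function $w=Tf$ satisfies the equation in Assumption 4.1 with $g=f+(n-\zeta)w$. Hence $k^{-2}\|w\|_{H^2(K)}\le C\|f\|_0$. Its nodal interpolant $I_jw$ then satisfies
$$\|w-I_jw\|_1\le C(k^{-1}h_j+h_j^2)\,k^2\|f\|_0\le C\eta_j\|f\|_0.$$
Since $T^*f=\overline{T\overline f}$, Assumption 2.2 follows.

By the additive Schwarz identity [29, Lemma 2.5],
$$\|v\|_{G_j}^2=\Lambda\min\Big\{\sum_\ell\|v_\ell\|_1^2\ :\ v=\sum_\ell v_\ell,\ v_\ell\in\mathcal V_{j,\ell}\Big\}.$$
For every such splitting, finite overlap gives $\|v\|_i^2\le\Lambda\sum_\ell\|v_\ell\|_i^2$ for $i=0,1$. The case $i=1$ is the first bound in (2.3).

The Hölder and Gagliardo–Nirenberg inequalities give
$$\|v_\ell\|_0\le C|\operatorname{supp}v_\ell|^{1/d}\|v_\ell\|_{H^1(\Omega)}\le C\eta_j\|v_\ell\|_1.$$
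The case $i=0$ therefore gives $\|v\|_0\le C\eta_j\|v\|_{G_j}$.

For the remaining bound, split $v$ by assigning each degree of freedom to one index set. The inverse inequality and the $L^2$ stability of the nodal basis give
$$\sum_\ell\|v_\ell\|_1^2\le C\eta_j^{-2}\sum_\ell\|v_\ell\|_0^2\le C\eta_j^{-2}\|v\|_0^2.\qquad∎$$

## 5. A lower bound for all deterministic algorithms

### 5.1. Statement of the lower bound

We perturb a background medium $n_0$ that has a quasimode spread over a fixed volume. In this section, $a(\cdot,\cdot)$ denotes the form (1.1) with $n=n_0$. Fix an open cube $U\subset\Omega$ on which $A=I$, and a constant $K\ge1$.

**Assumption 5.1.** We have $C_{\rm sol}(n_0)\le\rho/2$. Moreover, there exist $u_0\in\mathcal V$ and $f_0,f_0^*\in L^2(\Omega)$ such that
$$a(u_0,v)=(f_0,v)_0,\qquad a(v,u_0)=(v,f_0^*)_0\qquad\text{for all }v\in\mathcal V,$$
and
$$\|f_0\|_0,\ \|f_0^*\|_0\le\rho^{-1},\qquad\|u_0\|_{L^\infty(U)}\le K,\qquad\|u_0\|_{L^2(U)}\ge K^{-1}.$$

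**Example 5.2.** Let $\Omega=(0,1)^d$, $A=I$, and $\Gamma_D=\emptyset$. In both of the following cases, Assumption 5.1 holds with $K$ independent of $k$ and $\rho$.

(a) *The impedance problem.* Let $\beta=1$ and $n_0=1$. Then $C_{\rm sol}(n_0)\le C_0k$ for all $k\geq1$, with $C_0$ depending only on $d$ [26, 9]. Let $\rho=C_*k$ for a fixed $C_*\ge2C_0$. Take $u_0=c_*\chi e^{{\rm i}kx_1}$, where $\chi\in C_c^\infty(\Omega)$ equals one on a smaller cube $U$. Then $f_0=f_0^*=(-k^{-2}\Delta-1)u_0$ has norm at most $Cc_*/k$. This is at most $\rho^{-1}$ for a sufficiently small fixed $c_*$.

(b) *A weakly damped cavity.* Let $\beta=0$ and $k\in\pi\mathbb N$. For any $\rho\ge4$, let $n_0=1+4{\rm i}/\rho$. Taking the imaginary and then the real part of $a(u,u)=(f,u)_0$ gives $C_{\rm sol}(n_0)\le\sqrt3\rho/4$. Take $U=\Omega$, $u_0=\frac14\cos(kx_1)$, and $f_0=-f_0^*=-4{\rm i}u_0/\rho$.

**Theorem 5.3.** *There exist $c,\rho_0>0$, depending only on $\Omega,A,\beta,n_{\max},U$, and $K$, such that the following is true. Suppose that Assumption 5.1 holds with $k\ge1$ and $\rho\ge\rho_0$. Let $0<\tau\le c$, and let $\mathcal L_1,\dots,\mathcal L_m$ be real-valued linear functionals on $C^\infty(\overline\Omega;\mathbb R)$, where*
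$$m\le c\,(k^2\rho/\tau)^{d/2}.$$
*Then there exists $\psi\in C^\infty(\overline\Omega;\mathbb R)$ such that*

- $\mathcal L_1\psi=\dots=\mathcal L_m\psi=0$,
- $\|\psi\|_{L^\infty}\le1/2$ *and* $C_{\rm sol}(n_0+\psi)\le\rho$,
- *the solution $u$ with medium $n_0+\psi$ and data $f_0$ satisfies* $\|u-u_0\|_0>2\tau$.

### 5.2. Proof of Theorem 5.3

We assume throughout that $\rho\ge1$. Note that $\|u_0\|_1\le1/2$.

*Step 1: the perturbation.* Let $\phi(y):=c_\phi\prod_i\exp\big(-1/(y_i(1-y_i))\big)$ on $(0,1)^d$, extended by zero. Choose $c_\phi>0$ so that $\|\Delta\phi\|_{L^\infty}\le1/2$. Fix $s\in(0,1)$ with
$$2s|U|K^2\le\tfrac12K^{-2}.$$
Since $\nabla\phi\ne0$ almost everywhere in $(0,1)^d$, there exists $c_0>0$ such that $|\nabla\phi|^2\ge c_0$ on $(0,1)^d$, except on a set of measure at most $s$.

Divide $U$ into $M$ cubes $x^{(i)}+(0,H)^d$, with $H$ to be chosen in Step 5. Let $\eta:=kH$, and suppose that $\eta\le1$ and $m\le sM$. For $t\in[-1,1]^M$, let
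$$\sigma(x):=\eta^2\sum_{i=1}^Mt_i\,\phi\Big(\frac{x-x^{(i)}}H\Big),\qquad\psi:=k^{-2}\Delta\sigma,\qquad W:=k^{-2}|\nabla\sigma|^2.$$
Then
$$\|\psi\|_{L^\infty}\le\tfrac12,\qquad\|\sigma\|_{L^\infty}+\|W\|_{L^\infty}\le C\eta^2. \tag{5.1}$$

The vectors $t\in[-1,1]^M$ for which $\mathcal L_1\psi=\dots=\mathcal L_m\psi=0$ form a non-empty compact convex set. Let $t$ be an extreme point of this set. At most $m$ of its coordinates lie in $(-1,1)$. Indeed, otherwise those coordinates could be moved in two opposite directions without violating the $m$ constraints.

Consequently, $W\ge c_0\eta^2$ on $U$, except on a set of measure at most $2s|U|$. By the choice of $s$,
$$\int_UW|u_0|^2\ge c_1\eta^2,\qquad\text{where }c_1:=\tfrac12c_0K^{-2}. \tag{5.2}$$
Replacing $t$ by $-t$ preserves both $W$ and the constraints. We may therefore also assume that
$$\int_U\sigma\big(k^{-2}|\nabla u_0|^2-(\operatorname{Re}n_0)|u_0|^2\big)\ge0. \tag{5.3}$$

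*Step 2: a change of unknown.* We use the classical ground-state substitution. For $v,w\in\mathcal V$,
$$\nabla(e^{-\sigma}v)\cdot\overline{\nabla(e^{-\sigma}w)}=e^{-2\sigma}\big(\nabla v\cdot\overline{\nabla w}-\nabla\sigma\cdot\nabla(v\overline w)+|\nabla\sigma|^2v\overline w\big).$$
We integrate the middle term by parts, using that $\sigma$ and $\nabla\sigma$ vanish on $\partial U$. This gives
$$k^{-2}\int_U\nabla(e^{-\sigma}v)\cdot\overline{\nabla(e^{-\sigma}w)}=\int_Ue^{-2\sigma}\big(k^{-2}\nabla v\cdot\overline{\nabla w}+(\psi-W)v\overline w\big).$$
Let $a_\psi$ be the form (1.1) with medium $n_0+\psi$. The terms containing $\psi$ cancel, and we obtain
$$a_\psi(e^{-\sigma}v,e^{-\sigma}w)=a(v,w)-\mathcal E(v,w),$$
where
$$\mathcal E(v,w):=\int_U(1-e^{-2\sigma})\big(k^{-2}\nabla v\cdot\overline{\nabla w}-n_0v\overline w\big)+\int_Ue^{-2\sigma}Wv\overline w.$$
Since $1-e^{-2\sigma}=2\sigma+O(\eta^4)$, (5.1)–(5.3) imply that
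$$|\mathcal E(v,w)|\le C\eta^2\|v\|_1\|w\|_1,\qquad\operatorname{Re}\mathcal E(u_0,u_0)\ge c_1\eta^2-C\eta^4. \tag{5.4}$$

*Step 3: stability of the perturbed medium.* Multiplication by $e^{-\sigma}$ is an automorphism of $\mathcal V$ with norm at most $1+C\eta$. Thus $u=e^{-\sigma}v$ solves the problem with medium $n_0+\psi$ and data $f$ if and only if
$$a(v,w)=\mathcal E(v,w)+(e^{-\sigma}f,w)_0\qquad\text{for all }w\in\mathcal V. \tag{5.5}$$

Let $\mathcal S$ be the solution operator for $n_0$. Given $F\in\mathcal V^*$, let $y$ solve $a^+(y,\cdot)=F$. Then $y+\zeta\mathcal Sy$ solves the background problem with data $F$, and has norm at most $C\rho\|F\|_{\mathcal V^*}$.

If $\rho\eta^2$ is sufficiently small, (5.5) therefore has a unique solution by a Neumann series, and
$$\|v\|_1\le\tfrac12\rho(1+C\eta^2)\|f\|_0+C\rho\eta^2\|v\|_1.$$
Reducing the bound on $\rho\eta^2$ if necessary, we conclude that $C_{\rm sol}(n_0+\psi)\le\rho$.

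*Step 4: the solution changes.* Let $f=f_0$, so that $\|v\|_1\le C$. By (5.5),
$$a(v-u_0,w)=\mathcal E(v,w)+\big((e^{-\sigma}-1)f_0,w\big)_0\qquad\text{for all }w\in\mathcal V.$$
Hence $\|v-u_0\|_1\le C\rho\eta^2$. Now take $w=u_0$. The left-hand side becomes $(v-u_0,f_0^*)_0$, and so, by (5.4),
$$\begin{aligned}\rho^{-1}\|v-u_0\|_0&\ge\operatorname{Re}\mathcal E(u_0,u_0)-|\mathcal E(v-u_0,u_0)|-C\eta^2\rho^{-1}\\ &\ge\eta^2\big(c_1-C\rho\eta^2-C\rho^{-1}\big).\end{aligned}$$
Also $\|u-v\|_0\le C\eta^2$. Thus there exist $c_2\in(0,1]$ and $\rho_0\geq1$ such that, if $\rho\eta^2\le c_2$ and $\rho\ge\rho_0$, then Step 3 applies and
$$\|u-u_0\|_0\ge\tfrac12c_1\rho\eta^2.$$

*Step 5: the choice of $H$.* For $\tau$ sufficiently small, we can choose $H$, equal to the side length of $U$ divided by an integer, so that
$$5\tau/c_1\le\rho(kH)^2\le20\tau/c_1\le c_2.$$
Then $\|u-u_0\|_0>2\tau$. Furthermore, $M=|U|H^{-d}\ge|U|\big(c_1k^2\rho/(20\tau)\big)^{d/2}$. The requirement $m\le sM$ therefore holds if the constant $c$ in the statement is sufficiently small. ∎

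## 6. Rigorous statements of Theorems 1.1 and 1.2

**Theorem 6.1 (Theorem 3.1 applied with piecewise-polynomial spaces).** *Consider the problem of §1.2.1 with the spaces of §4.1, and suppose that Assumption 4.1 holds. Choose $b$ and $\gamma$ as follows.*

- *If $d=3$, let $b=2$ and $\gamma=7$.*
- *If $d=2$, fix $\delta>0$. Let $\gamma=\lceil2b^2\log(2b)\rceil$, where $b$ is a power of two so large that $\gamma\le b^{2+\delta}$.*

*There exist $\kappa,\nu,\nu_0,\omega,c$, and $C$, independent of $k\ge1$ and $h$ and depending on $n$ only through $n_{\max}$, such that the following holds.*

*If $(kh)^2\rho\le c$ for some $\rho\ge\max\{1,C_{\rm sol}\}$, then $\mathsf A$ is invertible, and (3.3)–(3.5) hold with $u_J=u_h$ and $\eta_J=kh$.*

*Given the finest-level matrices, the set-up and the storage cost at most $CN$. One iteration costs at most $CN$ if $d=3$, and at most $CN(kh)^{-\delta}$ if $d=2$.*

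*Proof.* Take the parameters given by Theorem 3.1 for the constants in Lemma 4.3, and reduce $c$ so that $c\le\kappa^4$. Then $kh\le\kappa^2$. The hierarchy of §1.2.2 therefore exists and satisfies (2.4), and Theorem 3.1 applies.

Level $j$ has $N_j\le Cb^{-d(J-j)}N$ unknowns. Its matrices have a bounded number of entries in each row. They are obtained from those on the next finer level by sparse products and inversions of bounded size. Summing over $j$ bounds the set-up and the storage by $CN$.

One application of $\mathsf B_J$ involves $\gamma^{J-j}$ applications of $\mathsf B_j$. Each of these costs at most $CN_j$, apart from its recursive calls. The total is at most
$$CN\sum_{i=0}^J\big(\gamma b^{-d}\big)^i.$$
If $d=3$, the sum is at most $\sum_i(7/8)^i=8$. If $d=2$, it is at most $Cb^{\delta J}\le C(kh)^{-\delta}$. ∎

For either case in Example 5.2, consider the inputs
$$n=n_0+\psi,\quad\psi\in L^\infty\big(\Omega;[-\tfrac12,\tfrac12]\big),\quad C_{\rm sol}(n)\le\rho,\quad\|f\|_0\le\rho^{-1}. \tag{6.1}$$
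An algorithm is given $k,\rho,\tau$, and $n_0$. It accesses $\psi$ and $f$ through real-valued linear functionals. Its choice of the next functional, its decision to stop, and its output are deterministic functions of the values seen so far. Each evaluation and each arithmetic operation has unit cost.

Let $\operatorname{comp}(k,\rho,\tau)$ be the least worst-case cost among algorithms whose output is within $\tau$ of $u$ in $L^2(\Omega)$ for all inputs (6.1).

**Corollary 6.2 (The complexity of the Helmholtz problem).** *In either case of Example 5.2, there exist $c,C,\rho_0>0$ such that, for $\rho\ge\rho_0$ and $0<\tau\le c$,*
$$c\Big(\frac{k^2\rho}\tau\Big)^{3/2}\le\operatorname{comp}(k,\rho,\tau)\le C\Big(\frac{k^2\rho}\tau\Big)^{3/2}\log\frac1\tau\qquad\text{if }d=3.$$
*If $d=2$, then for every $\delta>0$ there exists $C_\delta$ such that*
$$c\,\frac{k^2\rho}\tau\le\operatorname{comp}(k,\rho,\tau)\le C_\delta\,\frac{k^2\rho}\tau\Big(\frac\rho\tau\Big)^\delta.$$

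Case (a) of Example 5.2, in which $\rho=C_*k$, gives Theorem 1.2.

*Proof.* For the upper bounds, Assumption 4.1 holds by Remark 4.2. Take $p=1$, and let $h$ be the largest dyadic meshwidth with $\rho(kh)^2\le c'\tau$, where $c'$ is a sufficiently small constant. Then $N\le C(k^2\rho/\tau)^{d/2}$. Assembling the system requires $O(N)$ linear functionals of $\psi$ and $f$.

By (6.1), $\|u\|_0\le1$ and $\|f\|_0\le1$. Hence (3.5) gives $\|u-u_h\|_0\le\tau/2$. By (3.4), $O(\log(1/\tau))$ iterations give $\|u_h-u^m\|_0\le\tau/2$. The upper bounds now follow from Theorem 6.1. In 2-d, $(kh)^{-\delta}\le C(\rho/\tau)^{\delta/2}$, and the remaining power of $\rho/\tau$ absorbs the logarithm.

For the lower bounds, run any admissible algorithm on the input $(n_0,f_0)$. Suppose that it evaluates at most $c(k^2\rho/\tau)^{d/2}$ functionals of the medium. Let $\psi$ be given by Theorem 5.3 for these functionals. The input $(n_0+\psi,f_0)$ satisfies (6.1). By induction over its steps, the algorithm sees the same values on both inputs, and so returns the same output. The two solutions are more than $2\tau$ apart. The error therefore exceeds $\tau$ for one of the inputs, which is a contradiction. ∎

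## Appendix A. The matrix form of the operators $B_j$

Let $\{\varphi_i\}$ be the nodal basis of $\mathcal V_j$. Represent an iterate $x\in\mathcal V_j$ by its coefficient vector $\mathbf x$. Represent a residual $r\in\mathcal V_j$ by the vector $\mathbf r$ with entries $(r,\varphi_i)_0$. Then

- the residual $L_jx$ is represented by $\mathsf A_j\mathbf x$,
- the residual $\Pi_{j-1}r$ is represented by $\mathsf R_j\mathbf r$, and
- the iterate $G_jr$ is represented by $\mathsf G_j\mathbf r$.

The two lines of (1.5) multiply the error $L_j^{-1}r-x$ by $I-B_{j-1}\Pi_{j-1}L_j$ and $S_j^\nu$, respectively. Hence $\mathsf B_j$ represents the operator $B_j$ defined by (2.6). In particular, no mass matrix is inverted. The operators $T_j$ and $Q_j$ appear only in the analysis.

## References

[1] O. Axelsson and P. S. Vassilevski, *Algebraic multilevel preconditioning methods. I*, Numer. Math., 56 (1989).

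[2] I. Babuška and S. A. Sauter, *Is the pollution effect of the FEM avoidable for the Helmholtz equation considering high wave numbers?*, SIAM J. Numer. Anal., 34 (1997).

[3] R. E. Bank, *A comparison of two multilevel iterative methods for nonsymmetric and indefinite elliptic finite element equations*, SIAM J. Numer. Anal., 18 (1981).

[4] J. Bey, *Tetrahedral grid refinement*, Computing, 55 (1995).

[5] X.-C. Cai and O. B. Widlund, *Domain decomposition algorithms for indefinite elliptic problems*, SIAM J. Sci. Statist. Comput., 13 (1992).

[6] T. Chaumont-Frelet, S. Nicaise, and J. Tomezyk, *Uniform a priori estimates for elliptic problems with impedance boundary conditions*, Commun. Pure Appl. Anal., 19 (2020).

[7] P.-H. Cocquet and M. J. Gander, *How large a shift is needed in the shifted Helmholtz preconditioner for its effective inversion by multigrid?*, SIAM J. Sci. Comput., 39 (2017).

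[8] S. Cools, B. Reps, and W. Vanroose, *A new level-dependent coarse grid correction scheme for indefinite Helmholtz problems*, Numer. Linear Algebra Appl., 21 (2014).

[9] P. Cummings and X. Feng, *Sharp regularity coefficient estimates for complex-valued acoustic and elastic Helmholtz equations*, Math. Models Methods Appl. Sci., 16 (2006).

[10] V. Duchêne, I. Vukićević, and M. I. Weinstein, *Scattering and localization properties of highly oscillatory potentials*, Comm. Pure Appl. Math., 67 (2014).

[11] B. Engquist and L. Ying, *Sweeping preconditioner for the Helmholtz equation: moving perfectly matched layers*, Multiscale Model. Simul., 9 (2011).

[12] Y. A. Erlangga, C. W. Oosterlee, and C. Vuik, *A novel multigrid based preconditioner for heterogeneous Helmholtz problems*, SIAM J. Sci. Comput., 27 (2006).

[13] O. G. Ernst and M. J. Gander, *Why it is difficult to solve Helmholtz problems with classical iterative methods*, in Numerical Analysis of Multiscale Problems, Springer, 2012.

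[14] S. Fu, S. Gong, G. Li, and Y. Wang, *Discrete edge multiscale space based hybrid Schwarz preconditioner for high-frequency Helmholtz problems*, arXiv:2610.19354.

[15] J. Galkowski, M. Meliani, and E. A. Spence, *The $hp$-FEM does not suffer from the pollution effect for piecewise-smooth Helmholtz problems with Gevrey regularity at boundaries*, arXiv:2607.16073.

[16] J. Galkowski and E. A. Spence, *Convergence theory for two-level hybrid Schwarz preconditioners for high-frequency Helmholtz problems*, arXiv preprint, January 2025.

[17] J. Galkowski and E. A. Spence, *Sharp preasymptotic error bounds for the Helmholtz $h$-FEM*, SIAM J. Numer. Anal., 63 (2025).

[18] J. Galkowski, E. A. Spence, and P.-H. Tournier, *Two-level hybrid Schwarz preconditioners with preasymptotic piecewise-polynomial coarse spaces for the high-frequency Helmholtz equation*, arXiv:2610.11774.

[19] M. J. Gander, I. G. Graham, and E. A. Spence, *Applying GMRES to the Helmholtz equation with shifted Laplacian preconditioning: what is the largest shift for which wavenumber-independent convergence is guaranteed?*, Numer. Math., 131 (2015).

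[20] I. G. Graham and E. A. Spence, *Theory of two-level Schwarz preconditioners with piecewise-polynomial coarse spaces for the high-frequency Helmholtz equation*, arXiv:2501.15976.

[21] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.

[22] W. Hackbusch, *Multi-Grid Methods and Applications*, Springer, 1985.

[23] F. Ihlenburg and I. Babuška, *Finite element solution of the Helmholtz equation with high wave number. Part I: The $h$-version of the FEM*, Comput. Math. Appl., 30 (1995).

[24] C. Ma, C. Alber, and R. Scheichl, *Two-level restricted additive Schwarz preconditioner based on multiscale spectral generalized FEM for heterogeneous Helmholtz problems*, arXiv preprint, 2024.

[25] W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.

[26] J. M. Melenk, *On Generalized Finite Element Methods*, PhD thesis, University of Maryland, 1995.

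[27] J. M. Melenk and S. Sauter, *Convergence analysis for finite element discretizations of the Helmholtz equation with Dirichlet-to-Neumann boundary conditions*, Math. Comp., 79 (2010).

[28] D. Peterseim, *Eliminating the pollution effect in Helmholtz problems by local subscale correction*, Math. Comp., 86 (2017).

[29] A. Toselli and O. Widlund, *Domain Decomposition Methods: Algorithms and Theory*, Springer, 2005.

[30] J. F. Traub, G. W. Wasilkowski, and H. Woźniakowski, *Information-Based Complexity*, Academic Press, 1988.

[31] H. Wu, *Pre-asymptotic error analysis of CIP-FEM and FEM for the Helmholtz equation with high wave number. Part I: linear version*, IMA J. Numer. Anal., 34 (2014).

[32] Y. Xie, Y. Yu, S. Gong, I. G. Graham, and C.-S. Zhang, *Massively parallel Schwarz methods for the high-frequency Helmholtz equation with $O(k)$ convergence*, arXiv:2611.01075.
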